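\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}\newcommand{\W}{\mathbb W}
\newcommand{\GG}{\mathbf G}\newcommand{\pp}{\mathbf p}\newcommand{\cc}{\mathbf c}
\newcommand{\TT}{\mathbf T}\newcommand{\rr}{\boldsymbol\rho}
\newcommand{\LL}{\mathcal L}\newcommand{\eps}{\varepsilon}
\newcommand{\mf}{\mathfrak}\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Cor}{Cor}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ex}{ex}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\re}{Re}

\title{Rates of mixing for isometric extensions of Anosov flows}
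\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a compact connected Lie group. We study the decay of correlations for ergodic $G$-extensions of smooth transitive Anosov flows, with respect to the lift of any H\"older equilibrium state. For the volume, Ceki\'c and Lefeuvre proved rapid mixing under a linear independence condition on the curvature of the dynamical connection. We show that their condition is equivalent to decay at the rate $e^{-ct^{1/3}}$, and that rapid mixing itself is equivalent to a Diophantine condition in cohomology. Under their condition, all correlations decay exponentially, except possibly those carried by a flat semisimple quotient. We deduce that the exponential mixing which they expected is equivalent to the spectral gap conjecture for dense subgroups of compact semisimple Lie groups.
\end{abstract}

\maketitle

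\section{Introduction}

Let $\varphi$ be a $C^\infty$ transitive Anosov flow on a closed connected manifold $M$. Let $G$ be a compact connected Lie group, $\pi:P\to M$ a $G$-principal bundle, and $\psi$ a $C^\infty$ flow on $P$ which covers $\varphi$ and commutes with $G$. Fix the equilibrium state of a H\"older potential on $M$, for instance the invariant volume if there is one. Its lift to $P$ by Haar measure is denoted by $\mu$. We are interested in
\[
\Cor_t(f_1,f_2):=\int_P(f_1\circ\psi_t)f_2\,d\mu-\int_Pf_1\,d\mu\int_Pf_2\,d\mu,\qquad t\ge1 .
\]
The flow is \emph{rapid mixing} if for each $k$ there are $r,C$ with $|\Cor_t(f_1,f_2)|\le Ct^{-k}\|f_1\|_{C^r}\|f_2\|_{C^r}$. We say that a bilinear expression is $O(e^{-ct^\kappa})$ \emph{on H\"older functions} if, for each $\beta>0$, it is bounded by $Ce^{-ct^\kappa}\|f_1\|_{C^\beta}\|f_2\|_{C^\beta}$ for some $C,c>0$.

The statements require some vocabulary. Let $\alpha$ be the Anosov $1$-form of $\varphi$. Let $\Theta$ be the $1$-form of the \emph{dynamical connection} on $P$, whose horizontal space is spanned by the flow, stable and unstable directions of $\psi$. Both forms are H\"older continuous. Write $\Theta_1,\dots,\Theta_a$ for the components of $\Theta$ along the centre $\mf z$ of $\mf g$. Then $d\Theta_j=\pi^*F_j$ for distributional $2$-forms $F_j$ on $M$. Define
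\[
\mc E\subset H^1(P;\R)
\]
to be the space of classes of those real linear combinations of $\pi^*\alpha,\Theta_1,\dots,\Theta_a$ which are closed. No non-trivial combination is exact (see \S\ref{ss:connection}), so $\mc E=0$ if and only if $d\alpha,F_1,\dots,F_a$ are linearly independent. We call $\mc E$ \emph{Diophantine} if there is $C>0$ such that
\[
\dist(m,\mc E)\ge C^{-1}|m|^{-C},\qquad\forall m\in H^1(P;\Z)\setminus\{0\}.
\]
Finally, $\psi^F$ is the flow induced on the flag bundle $F=P/T$, where $T$ is a maximal torus, and $f^H$ is the average of $f$ over a closed normal subgroup $H$ of $G$.

\begin{theorem}\label{t:main}
Assume that $\psi^F$ is ergodic.
\begin{enumerate}
\item[(i)] If $d\alpha,F_1,\dots,F_a$ are linearly independent, then $\Cor_t=O(e^{-ct^{1/3}})$ on H\"older functions. If they are not, then for each integer $r\ge1$ the norm of $\Cor_t$ on $C^r\times C^r$ is at least $ct^{-2rb_1(P)}$ along a sequence $t\to\infty$, where $b_1(P)$ is the first Betti number.
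\item[(ii)] The flow $\psi$ is rapid mixing if and only if $\mc E$ is Diophantine.
\item[(iii)] In all cases, $\Cor_t(f_1,f_2)=\Cor_t(f_1^{[G,G]},f_2^{[G,G]})+O(e^{-ct^{1/3}})$ on H\"older functions.
\end{enumerate}
\end{theorem}

The assumption on $\psi^F$ is necessary for $\psi$ to be ergodic. When $\mu$ is a volume, Ceki\'c and Lefeuvre \cite[Theorem 4.1.1]{CL} proved that linear independence implies rapid mixing, and that $\psi$ is rapid mixing exactly when its quotient on $P/[G,G]$ is. Items (i) and (iii) strengthen these two statements, and Item (ii) replaces their sufficient condition by a necessary and sufficient one.

\subsection{Exponential mixing and the flat quotient}
A simple ideal of $\mf g$ is called \emph{flat} if the corresponding component of the distributional curvature $d\Theta+\frac12[\Theta,\Theta]$ vanishes. Write $\mf g=\mf z\oplus\mf s\oplus\mf q$, where $\mf q$ is the sum of the flat simple ideals and $\mf s$ the sum of the others. Let $N\leqslant G$ be the closed connected subgroup with Lie algebra $\mf z\oplus\mf s$, and set $Q:=G/N$. Then $P/N$ is a flat bundle with semisimple, possibly trivial, structure group $Q$. If $\psi^F$ is ergodic, its monodromy group $\Gamma$ is dense in $Q$ (Lemma \ref{l:transitive}).

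Write $|\rho|$ for the norm of the highest weight of an irreducible unitary representation $\rho$. Given a finite generating set $\mc S$ of $\Gamma$, let $\gamma(R)$ be the largest number in $[0,1]$ such that
\[
\sum_{g\in\mc S}|\rho(g)v-v|^2\ge\gamma(R)|v|^2
\]
for all vectors $v$ in all non-trivial irreducible representations of $Q$ with $|\rho|\le R$. For $A\ge0$, consider the property
\begin{equation}\tag{$\mathrm{Gap}_A$}
\exists c>0,\ \forall R\ge2,\qquad\gamma(R)\ge c(\log R)^{-A}.
\end{equation}
By a theorem of Varj\'u \cite[Theorem 6]{Var}, every finitely generated dense subgroup satisfies $(\mathrm{Gap}_2)$. Property $(\mathrm{Gap}_0)$ means that $\Gamma$ has a \emph{spectral gap}.

\begin{theorem}\label{t:flat}
Assume that $\psi^F$ is ergodic and that $d\alpha,F_1,\dots,F_a$ are linearly independent. Then, on H\"older functions,
\[
\Cor_t(f_1,f_2)=\Cor_t(f_1^N,f_2^N)+O(e^{-ct}).
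\]
If $\Gamma$ satisfies $(\mathrm{Gap}_A)$, then $\Cor_t=O(e^{-ct^{1/(1+A)}})$ on H\"older functions.
\end{theorem}

Thus $\psi$ mixes exponentially whenever $\Gamma$ has a spectral gap. This is the case if $Q$ is trivial, if $\pi_1(M)$ has property (T), or if $\mathrm{Ad}(\Gamma)$ consists of matrices with algebraic entries \cite{BG,BdS,HdS}. The relation between $A$ and the rate cannot be improved:

\begin{theorem}\label{t:sharp}
Let $\Gamma$ be a finitely generated dense subgroup of a compact connected semisimple Lie group $Q$. There is an ergodic $Q$-extension of the geodesic flow of a closed hyperbolic surface such that, for the volume and for each $A\ge0$, one has $\Cor_t=O(e^{-ct^{1/(1+A)}})$ on H\"older functions if and only if $\Gamma$ satisfies $(\mathrm{Gap}_A)$.
\end{theorem}

\begin{corollary}\label{c:conj}
The following assertions are equivalent.
\begin{enumerate}
\item[(i)] Every extension as in Theorem \ref{t:flat} is exponentially mixing.
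\item[(ii)] Every volume-preserving extension as in Theorem \ref{t:flat} is exponentially mixing.
\item[(iii)] Every finitely generated dense subgroup of a compact connected semisimple Lie group has a spectral gap.
\end{enumerate}
\end{corollary}

\subsection{Previous work}
Dolgopyat \cite{Dol02} related rapid mixing of compact extensions of hyperbolic maps to Diophantine properties of the transitivity group. For flows, besides \cite{CL}, sufficient conditions for rapid mixing were given by Pollicott and Zhang \cite{PZ} and by Zhang \cite{Zha}. Exponential mixing of the base flow was proved by Dolgopyat \cite{Dol98} for $C^1$ non-integrable strong foliations, by Liverani \cite{Liv} for contact flows, and by Tsujii and Zhang \cite{TZ} for mixing flows in dimension three. Siddiqi \cite{Sid} treated locally accessible extensions with $C^1$ foliations.

The closest work is that of Wu \cite{Wu}, who proves exponential mixing of ergodic frame flows in negative curvature, for all H\"older equilibrium states. There the base flow is contact, and a curvature identity excludes flat quotients. Here we allow flat directions, both Abelian and semisimple, and we impose no condition on the base flow.

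\subsection{Perspectives}
Assertion (ii) of Corollary \ref{c:conj} is the expectation formulated in \cite[\S4.1.3]{CL}. Assertion (iii) is the spectral gap conjecture, which is open, and we prove neither. Theorems \ref{t:flat} and \ref{t:sharp} show that improving the exponent $1/3$ in Theorem \ref{t:main} is entirely a question about compact groups. We also do not know whether exponential mixing of one arbitrary extension forces its own group $\Gamma$ to have a spectral gap.

\subsection{Proof strategy}
We decompose functions along the representations of $\R\times G$, and measure the frequency of a representation only in the directions in which the connection is curved. At bounded frequency, which still covers infinitely many representations, the resolvent is controlled by the monodromy. At high frequency, we prove a power saving for an oscillatory integral operator whose kernel is the holonomy of stable--unstable quadrilaterals. This bound is uniform in the flat directions.

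Several ideas are borrowed. Approximating the holonomy by finite-dimensional families goes back to the templates of \cite{TZ}. Three further ingredients appear, for frame flows, in \cite{Wu}: a lower bound on the holonomy obtained by smoothing an almost parallel section; the approximation at the middle of an orbit segment, with jets of order $d-1$ used to detect a $d$-dimensional space; and the use of the product theorem of \cite{HdS}, for which \S\ref{s:hf2} follows the same route. We control the finite-dimensional families by a renewal argument (Proposition \ref{p:renewal}). Cancellation then comes from an induction on scales as in \cite{DJ}, and from a count of exceptional phases in the manner of Erd\H os and Kahane \cite{Kah}. Sparse sets of exceptional frequencies were applied to mixing by Khalil \cite{Kha}.

\subsection{Organization of the paper}
In \S\ref{s:dyn} we bound the holonomy from below and set up the coding. In \S\ref{s:ana} we study the holonomy on small cylinders. The theorems above are proved in \S\ref{s:proof}, assuming the high-frequency estimate. This estimate is established for characters in \S\ref{s:hf1} and in general in \S\ref{s:hf2}. The constants $C,c>0$ may change from line to line.

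\section{Dynamical preliminaries}\label{s:dyn}

The goal of this section is to turn non-vanishing of the curvature into a polynomial lower bound on the holonomy, and to express this bound symbolically.

\subsection{The dynamical connection}\label{ss:connection}
The group $\GG:=\R\times G$ acts locally freely on $P$ by $p\cdot(t,g):=\psi_t(p)g$. Its Lie algebra is $\mf a\oplus\mf s\oplus\mf q$, with $\mf a:=\R\oplus\mf z$, and we fix an invariant inner product on it. Let $Z$ and $S$ be the connected subgroups of $G$ with Lie algebras $\mf z$ and $\mf s$.

The form $\omega:=(\pi^*\alpha,\Theta)$ is a connection form for this action. It is $G$-equivariant, and invariant under $\psi$ and $Z$. Its kernel is the sum of the strong stable and unstable bundles of $\psi$. The corresponding leaves $W^s,W^u$ are uniformly smooth and vary H\"older continuously in the $C^0$ topology, hence in every $C^k$ topology by interpolation. Discs of radius $r$ in the leaves are denoted by $W^s_r(p)$ and $W^u_r(p)$.

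Let $\mf a_0^*$ be the space of $\eta\in\mf a^*$ such that $\eta\omega$ is closed. If $\eta\omega=du$, evaluating on the vector fields generated by $\mf a$ and integrating against $\mu$ gives $\eta=0$. So $\eta\mapsto[\eta\omega]$ is an isomorphism from $\mf a_0^*$ to $\mc E$. Let $\mf a_1\subset\mf a$ be the annihilator of $\mf a_0^*$, identify $\mf a_1^*$ with the orthogonal complement of $\mf a_0^*$, and set
\[
\mf h:=\mf a_1\oplus\mf s .
\]
The curvature of $\omega$ vanishes modulo $\mf h$. A continuous connection with zero distributional curvature has trivial holonomy along small loops, because the curvatures of its mollifications tend uniformly to zero. In particular $P/N$ is a flat bundle.

\begin{lemma}\label{l:transitive}
If $\psi^F$ is ergodic, there is $p_0\in P$ whose forward orbit accumulates everywhere in $P/Z$. In particular, $\Gamma$ is dense in $Q$.
\end{lemma}

\begin{proof}
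Since $\mu$ has full support, some $p_0$ has a forward limit set $Y$ which projects onto $F$. The set $H:=\{g\mid p_0g\in Y\}$ is a closed subsemigroup of $G$, hence a subgroup, and we have $YH=Y$ and $HT=G$.

Let $H'$ be the identity component of the image of $H$ in $G':=G/Z$. It acts transitively on the flag manifold, with Abelian stabilizer. The flag manifold is simply connected with non-zero Euler characteristic, so this stabilizer is a maximal torus of $H'$. Its second Betti number is therefore both the rank of $G'$ and the rank of $[H',H']$. Hence $\dim H'=\dim G'$, so that $HZ=G$ and $YZ=P$. The last claim follows because the closure of a flat leaf of $P/N$ is $\psi$-invariant.
\end{proof}

From now on $\psi^F$ is ergodic, and $p_0$ is such a point.

\subsection{Holonomy of small quadrilaterals}
Let $r$ be small, $q\in W^s_r(p)$ and $q'\in W^u_r(p)$. There is a unique small $\Delta=\Delta(p;q,q')\in\GG$ such that $W^u_{\rm loc}(q)\cdot\Delta$ meets $W^s_{\rm loc}(q')$. Translating the three points by an element of $\GG$ conjugates $\Delta$. Let $\mc D(p,r)$ be the set of these holonomies. It is connected, contains the identity, and lies in $\exp\mf h$.

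Let $\W$ be the orthogonal complement of the $S$-invariant vectors in the exterior algebra of $\mf s$, on which $\GG$ acts by the adjoint representation. We shall use that
\begin{equation}\label{e:fix}
\text{every proper closed connected subgroup of $S$ fixes a unit vector of }\W .
\end{equation}
Indeed, if its Lie algebra is not an ideal, we project the top exterior power of this algebra to $\W$. Otherwise we take a vector in the complementary ideal.

\begin{proposition}\label{p:seed}
There are $A,r_0>0$ and a $G$-invariant neighbourhood $U$ of $p_0$ such that, for $p\in U$, $r<r_0$, and all unit vectors $\eta\in\mf a_1^*$ and $v\in\W$,
\[
\sup_{\Delta\in\mc D(p,r)}|\eta(\log\Delta)|>r^A,\qquad\sup_{\Delta\in\mc D(p,r)}|\Delta v-v|>r^A .
\]
\end{proposition}

We need two lemmas. Let $\mc T_p:=\exp_p(E^u\oplus E^s)$ be a local transversal to the $\GG$-orbits, with its linear coordinates. The leaves $W^u\cdot\GG$ and $W^s\cdot\GG$ trace two transverse foliations on it. The first lemma is an approximate form of Journ\'e's lemma \cite{Jou}.

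\begin{lemma}\label{l:journe}
Let $A$ be an integer and let $u_0$ be a function on the ball of radius $r$ in $\mc T_p$. Assume that on each leaf of either foliation, $u_0$ is within $O(r^A)$ of a function whose $C^A$ norm is $O(1)$. Then on a ball of radius $cr$, the function $u_0$ is within $O(r^A)$ of a polynomial whose degree is bounded in terms of $A$.
\end{lemma}

\begin{proof}
Dilate by $1/r$. The leaves become graphs over the coordinate planes with slope $O(r^\beta)$, for some $\beta>0$. These graphs, and the restrictions of $u_0$ to them, are polynomials of degree at most $A$ up to errors $O(r^A)$.

Suppose that $|u_0-u|\le E$ on a cube of fixed size, where $u$ is a polynomial of bounded degree and $r^A\le E=O(1)$. Then $u$ has bounded coefficients. So on each leaf, $u_0-u$ is within $O(r^A)$ of a polynomial of bounded degree, whose size and gradient are $O(E)$. Let $z(\xi,\xi')$ be the intersection of the unstable leaf through $(0,\xi')$ with the stable leaf through $(\xi,0)$. Then $z(\xi,\xi')=(\xi,\xi')+O(r^\beta)$. Hence, in each of the variables $\xi,\xi'$ separately, $(u_0-u)\circ z$ is within $O(r^\beta E+r^A)$ of a polynomial of bounded degree.

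By Lagrange interpolation in $\xi$ and then in $\xi'$, it is within $O(r^\beta E+r^A)$ of a single polynomial $u'$ of bounded degree and of size $O(E)$. Therefore $u_0-u-u'=O(r^\beta E+r^A)$ on a smaller cube. We start from $u=0$ and repeat this step $\lceil A/\beta\rceil$ times.
\end{proof}

Write $\|\cdot\|_k$ for the $W^{k,\infty}$ norm. Let $\zeta$ be a section of $T^*P$ over $W^u_1(p)$, and let $\zeta_t$ be the restriction of $(\psi_t)_*\zeta$ to $W^u_1(\psi_tp)$. In the derivatives of $\zeta_t$, the $k$-th derivatives of $\zeta$ have coefficients $O_k(e^{(C-ck)t})$. By interpolation we can thus fix $k\ge2$ and $t_0>0$ such that
\begin{equation}\label{e:push}
\|\zeta_{t_0}\|_k\le\tfrac12\|\zeta\|_k+C\|\zeta\|_0 .
\end{equation}
Let $\mf r^u$ be the space of linear forms $\eta$ on the Lie algebra of $\GG$ such that the section $\eta\omega$ of $T^*P$ is uniformly $W^{k,\infty}$ on unit unstable discs. Define $\mf r^s$ similarly, and set $\mf r:=\mf r^u\cap\mf r^s$. This space is $G$-invariant. For $\eta\in\mf r$ the form $\eta\omega$ is $C^1$, since it has continuous derivatives along $W^u$, along $W^s$, and, by equivariance, along the $\GG$-orbits.

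\begin{lemma}\label{l:push}
There is $A_1$ such that the following holds for small $r$ and bounded $\eta$. If, on some disc $W^u_r(p)$, the form $\eta\omega$ is within $r^{A_1}$ of a section $\zeta$ with $\|\zeta\|_k\le r^{-k-2}$, then $\dist(\eta,\mf r^u)\le r^3$.
\end{lemma}

\begin{proof}
Suppose first that $\eta\omega$ is $W^{k,\infty}$ on one unstable disc. This disc meets $W^s(p_0)\cdot\GG$, so it contains a point whose forward orbit accumulates everywhere in $P/Z$. By \eqref{e:push} and continuity, $\eta\in\mf r^u$. Compactness now gives, for each $K$, a number $c_K>0$ with the following property: if $\eta\perp\mf r^u$ is a unit form, no section of norm $\|\cdot\|_k\le K$ on a unit unstable disc is within $c_K$ of $\eta\omega$.

In the situation of the lemma, write $\eta=\eta_0+d\eta_1$, where $\eta_0\in\mf r^u$, $\eta_1\perp\mf r^u$ and $|\eta_1|=1$. Assume that $d>r^3$. The section $(\zeta-\eta_0\omega)/d$ has norm $O(r^{-k-5})$ and is within $r^{A_1-3}$ of $\eta_1\omega$. Push it forward for a time $C\log(1/r)$, so that it is defined on a unit disc with norm at most $r^{-C}$. Then apply \eqref{e:push} for a further time $C\log(1/r)$. As $\omega$ is invariant, the error stays below $r^{A_1-C}$, with $C$ independent of $A_1$. If $A_1$ is large, we end with a section of bounded norm at distance $o(1)$ from $\eta_1\omega$, a contradiction.
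\end{proof}

\begin{proof}[Proof of Proposition \ref{p:seed}]
Fix an integer $A$ much larger than $A_1$ and than its stable analogue. If the statement fails, it fails along sequences with $r\to0$ and, after translation by $G$, with $p\to p_0$. We may assume that $\eta\to\eta_\infty$, respectively $v\to v_\infty$.

Each point near $p$ is uniquely of the form $p'\cdot h$, with $h\in\GG$ small and $p'$ on the local stable leaf of a point of $W^u_{\rm loc}(p)$. Set $u_0(p'\cdot h):=\eta(\log h)$ in the first case and $u_0(p'\cdot h):=h^{-1}v$ in the second. This function is constant on stable leaves. By assumption, it is constant up to $O(r^A)$ on unstable leaves, within distance $cr$ of $p$. By equivariance, its restriction to $\mc T_p$ satisfies the hypothesis of Lemma \ref{l:journe}.

Let $u$ be the equivariant extension of the resulting polynomial. Its derivatives of order $j$ are $O(r^{-j})$, and it is constant up to $O(r^A)$ on both families of strong leaves. By interpolation, its derivatives along these leaves are $O(r^{A/2-1})$. Its derivatives along the $\GG$-orbits are given by equivariance. Thus, on a ball of radius $cr$,
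\begin{equation}\label{e:parallel}
du-\eta\omega=O(r^{A/2-1}),\qquad\text{respectively}\qquad du+\omega\cdot u=O(r^{A/2-1}).
\end{equation}

\emph{First case.} Lemma \ref{l:push} and its stable analogue give $\eta'\in\mf r$ with $\eta'=\eta+O(r^3)$. Integrate \eqref{e:parallel} around coordinate squares of side $cr$ in $\mc T_p$, apply Stokes' formula to the $C^1$ form $\eta'\omega$, and divide by $r^2$. In the limit, $\eta_\infty\in\mf r$ and $d(\eta_\infty\omega)$ vanishes at $p_0$. This $2$-form is continuous and invariant under $\psi$ and $Z$, so it vanishes everywhere. Hence $\eta_\infty\in\mf a_0^*$, a contradiction.

\emph{Second case.} On $W^u_{cr}(p)$ we have $u=v+O(r^A)$, and likewise on $W^s_{cr}(p)$. By Lemma \ref{l:push}, $v_\infty$ belongs to the $G$-invariant space $\W'$ of those $v'$ for which all the forms $\xi\mapsto\langle\xi v',v''\rangle$, $v''\in\W$, lie in $\mf r$. The connection induced by $\omega$ in the representation $\W'$ is $C^1$. Project \eqref{e:parallel} to $\W'$ and apply Stokes' formula as before. We find that the curvature annihilates $v_\infty$ at $p_0$, hence everywhere. By equivariance it annihilates the subrepresentation generated by $v_\infty$. Some simple ideal of $\mf s$ acts non-trivially on this subrepresentation. That ideal is flat, contrary to the definition of $\mf s$.
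\end{proof}

\subsection{Symbolic model}
We use a Markov family of small proper rectangles \cite{Bow,BR}; see \cite{PP} for the standard facts on Gibbs measures. The rectangles are the vertices of a finite directed graph. Restrict to a cyclic class and replace the shift $\sigma$ by a power. We may then assume that every ordered pair of vertices is joined by an edge, and that all return times are large. The space of bi-infinite paths is
\[
\Sigma=\bigsqcup_i\Sigma_i^-\times\Sigma_i^+,
\]
where $z=(y,x)$ consists of a \emph{past} $y$ ending at the vertex $i$ and a \emph{future} $x$ starting at $i$. A suspension over $\Sigma$ maps onto $M$, and the equilibrium state is the image of the normalized measure $\nu\otimes dt$, for a Gibbs measure $\nu$.

On $\Sigma_i^-\times\Sigma_i^+$, the measure $\nu$ has a positive H\"older density with respect to the product of its normalized marginals $\nu^-$ and $\nu^+$. The transition probabilities of $\nu^\pm$ are bounded below. We write $[w]$ for the cylinder of a finite path $w$, and $[x]_j$, $[y]_j$ for the cylinders of length $j$ around $x$ and $y$.

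For each vertex $i$, fix $(y^i,x^i)$ and a lift to $P$ of the point which it codes. From this lift, follow $W^u$ and then $W^s$ to a point $\pp(y,x)$ lying over the local orbit coded by $(y,x)$. Following $W^s$ first and $W^u$ second gives a point $\pp'(y,x)$. Define $D$ and $\cc=(\tau,g)$, with values in $\GG$, by
\[
\pp(y,x)=\pp'(y,x)\cdot D(y,x),\qquad\pp(z)\cdot\cc(x)=\pp(\sigma z),
\]
with $D$ small and $\tau>0$ close to the return time. The cocycle $\cc$ depends only on $x$, because $\pp(\cdot,x)$ takes values in one stable leaf. Both maps are H\"older, $\log D$ takes values in $\mf h$, and $D(y^i,\cdot)=D(\cdot,x^i)=1$. The map $(z,t,g')\mapsto\pp(z)\cdot(t,g')$, $0\le t<\tau$, sends the normalized measure $\nu\otimes dt\otimes dg'$ to $\mu$.

Set $\cc_n=(\tau_n,g_n):=\cc\cdot(\cc\circ\sigma)\cdots(\cc\circ\sigma^{n-1})$. Since $\GG$ permutes the unstable leaves, a path $w$ of length $n$ from $i'$ to $i$ satisfies
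\begin{equation}\label{e:factor}
\cc_n(wx)=\cc_n(wx^i)\,D(y^{i'}w,x).
\end{equation}
The holonomy of the quadrilateral based at $\pp(y_0,x_0)$ with opposite corner over $(y,x)$ is
\begin{equation}\label{e:cross}
[y_0,y;x_0,x]:=D(y,x_0)^{-1}D(y,x)D(y_0,x)^{-1}D(y_0,x_0).
\end{equation}
Moreover, $[y_0,y;wx_0,wx]$ is conjugate to $[y_0w,yw;x_0,x]$ by $\cc_n(wx_0)$.

\begin{corollary}\label{c:seed}
There are a finite path $w_*$ and $A_2>0$ with the following property. Suppose that the path $w^-w^+$ has length $n$ and contains $w_*$. Then, for some $(y_0,x_0)$ in the rectangle $[w^-]\times[w^+]$, the holonomies \eqref{e:cross} with $(y,x)$ in this rectangle include a connected set $\mc D\ni1$ such that
\[
\sup_{\mc D}|\eta(\log\Delta)|>e^{-A_2n},\qquad\sup_{\mc D}|\Delta v-v|>e^{-A_2n}
\]
for all unit vectors $\eta\in\mf a_1^*$ and $v\in\W$.
\end{corollary}

\begin{proof}
After translation by $\GG$, we may assume that $p_0=\pp(z_0)$. Let $w_*$ be a central block of $z_0$ whose cylinder is sent into $U$ by $\pp$. Extend $w^-w^+$ on both sides by the itineraries of fixed interior points of the Markov rectangles; this defines $(y_0,x_0)$. Shift the sequence so that $w_*$ becomes central, and let $p\in U$ be the corresponding point. By the Markov property, the shifted rectangle codes the discs $W^s_r(p)$ and $W^u_r(p)$, modulo the local action of $\GG$, for $r=e^{-Cn}$. We take for $\mc D$ the appropriate conjugate of $\mc D(p,r)$.
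\end{proof}

Fix a vertex $i_0$, and call \emph{short} the periodic sequences of period at most $3$ which start at $i_0$.

\begin{lemma}\label{l:index}
The closed orbits coded by the short sequences generate a subgroup of finite index in $\pi_1(M)$.
\end{lemma}

\begin{proof}
Since any two vertices are joined by an edge, the short loops generate the fundamental group of the graph. Hence the coding map lifts to the connected cover $M'\to M$ associated with the subgroup in question. The image $Y$ of the lift is compact and invariant. It projects onto $M$, so it has interior points. Choose a periodic orbit of the suspension whose image lies in the interior. By invariance, the weak stable and weak unstable leaves of this image lie in $Y$, and each of them is dense in $Y$. So $Y$ is saturated by both weak foliations, hence open. Thus $M'=Y$ is compact.
\end{proof}

\section{Analytic preliminaries}\label{s:ana}

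We show in this section that, at most scales, the functions $D(y,\cdot)$ have the doubling properties of polynomials of bounded degree. Each statement has a counterpart for $D(\cdot,x)$, obtained by reversing time.

\subsection{Statement}
We regard $(\Sigma_i^+,\nu^+)$ as a probability space filtered by the cylinders $[x]_j$. Given a function $f$, let $|f|_j$ and $\osc_jf$ be the supremum of $|f|$ and the oscillation of $f$ on $[x]_j$. Given $\vartheta\in(0,1)$, let $[f]_j$ be the least constant such that $f$ oscillates by at most $[f]_j\vartheta^m$ on each subcylinder of $[x]_j$ of length $j+m$, $m\ge0$. These three quantities depend on $[x]_j$.

Let $\mc G$ be the family of functions $x\mapsto\Psi(D(y,x),D(y',x))$, where $y,y'\in\Sigma_i^-$ and $\Psi$ ranges over a fixed bounded subset of $C^\infty(\GG\times\GG;\R)$.

\begin{proposition}\label{p:renewal}
Let $A>0$. There are $\vartheta\in(0,1)$, constants $C,C',c>0$ and a finite-dimensional Euclidean space $(V,\|\cdot\|)$ with the following property. Let $n$ be large, $w$ a path of length $n$, and $\eps:=e^{-An}$. The elements of $V$ can be realized, linearly, as functions on $[w]$, a fixed element giving the constant $1$. Moreover, there are stopping times $n\le n_0<n_1<\cdots$ on $[w]$, with gaps $d_l:=n_{l+1}-n_l$, such that:
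\begin{enumerate}
\item[(i)] Each function of $\mc G$ is within $\eps$, on $[w]$, of some $f\in V$ with $\|f\|\le C$. Also, $|f|_n+[f]_n\le C\|f\|$ for all $f\in V$.
\item[(ii)] We have $\nu^+(n_0>2n\mid[w])\le Ce^{-cn}$ and $\nu^+(d_l>j\mid[x]_{n_l})\le Ce^{-cj}$.
\item[(iii)] For all $f\in V$ and $l\ge0$,
\[
[f]_{n_l}\le C\big(|f|_{n_l}+\eps\|f\|\big)\le e^{C'd_l}\big(|f|_{n_{l+1}}+\eps\|f\|\big).
\]
\end{enumerate}
\end{proposition}

\subsection{Jets of stable leaves}
For each past $y$, choose coordinates $(\xi,\xi',\xi'')$ on $P$ centred at $\pp'(y,x^i)$, in which the local unstable leaf is $\{\xi'=\xi''=0\}$ and its local $\GG$-saturation is $\{\xi''=0\}$. We let them depend continuously on $y$ in the $C^\infty$ topology. Let $\B$ be a fixed closed ball in the variable $\xi$. Let $\chi_y(x)$ be the $\xi$-coordinate of $\pp'(y,x)$, and $\Lambda_y$ the image of $\chi_y$. The rectangles are proper and small, so $\Lambda_y$ has non-empty interior and lies in $\frac14\B$.

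If the edge $e$ follows $y$, there is $h\in\GG$ such that $\pp'(ye,x)\cdot h=\pp'(y,ex)$ for all $x$. It induces an embedding $\iota_{y,e}:\B\to\B$, and $\|d\iota_{y,e}\|\le1/2$ because return times are large.

The stable leaf through $(\xi,0,0)$ is locally a graph over $\xi''$. Let $J_y(\xi)$ be the list of its Taylor coefficients of orders $1$ to $m_1$, and give weight $j$ to the coefficients of order $j$. Let $\TT_y(\xi)$ be the column vector of all monomials in $J_y(\xi)$ of weight at most $m_1m_2$, including $1$. The integers $m_1,m_2$ are chosen below. The map $\TT_y(\xi)$ is continuous in $(y,\xi)$ and uniformly H\"older in $\xi$. We claim that
\begin{equation}\label{e:linear}
\TT_y\circ\iota_{y,e}=\mathsf A_{y,e}\,\TT_{ye},
\end{equation}
where $\mathsf A_{y,e}(\xi)$ is an invertible matrix, smooth in $\xi$ and continuous in $y$ for the $C^\infty$ topology.

Indeed, the action of $h$ preserves $\{\xi''=0\}$. Apply it to a graph over $\xi''$ and expand in powers of $\xi''$. The coefficient of order $j$ is a polynomial in $J$, with coefficients smooth in $\xi$. Its weight is at most $j$ in the components $(\xi,\xi')$, and at most $j-1$ in the component $\xi''$. The latter property is preserved by inversion of formal series. So the coefficients of order $j$ of the image graph have weight at most $j$. The same applies to $h^{-1}$, and \eqref{e:linear} follows.

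For a row-vector valued function $\zeta$ on $\B$, set $\zeta^e:=(\zeta\circ\iota_{y,e})\mathsf A_{y,e}$. Define $\zeta^u$ and $\iota_{y,u}$ for a path $u$ by iteration, so that $(\zeta\TT_y)\circ\iota_{y,u}=\zeta^u\TT_{yu}$. We use the same notation for exterior powers of $\mathsf A$ and their direct sums. All derivatives of $\iota_{y,u}$ of orders $1$ to $k$ are $O_k(2^{-|u|})$. The chain rule therefore gives
\begin{align}
\|\zeta^u\|_k&\le C_ke^{C_0|u|}\big(2^{-k|u|}\|\zeta\|_k+\|\zeta\|_{k-1}\big),\label{e:upper}\\
|j^m_\xi\zeta^u|&\ge e^{-C_0|u|}\,|j^m_{\iota_{y,u}(\xi)}\zeta| .\label{e:lower}
\end{align}
Here $\|\cdot\|_k$ is the norm of $W^{k,\infty}(\B)$ and $j^m_\xi$ is the $m$-jet at $\xi$, both with the maximum norm. The integer $k$ is no longer that of \S\ref{s:dyn}. The constant $C_0$ may depend on $m$, but \emph{it does not depend on $k$}.

\subsection{A recurrence lemma}
For a subspace $\mc V$ of $W^{k,\infty}(\B)$ of dimension $d<k$, define its \emph{excess} by
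\[
\ex(\mc V):=\sup_{\xi\in\B}\log\frac{\vol\{\zeta\in\mc V\mid|j^{d-1}_\xi\zeta|\le1\}}{\vol\{\zeta\in\mc V\mid\|\zeta\|_k\le1\}}\in[0,\infty].
\]
If the excess is bounded, then $\|\zeta\|_k\le C|j_\xi^{d-1}\zeta|$ for all $\zeta\in\mc V$ and $\xi\in\B$.

A \emph{state} is a triple $(y,\mc V_1,\mc V_2)$, where $\mc V_1,\mc V_2$ are such spaces, of prescribed dimensions and attached to two prescribed cocycles as above. Its excess is $\ex(\mc V_1)+\ex(\mc V_2)$. After reading a path $u$, the state becomes $(yu,\mc V_1^u,\mc V_2^u)$. We let it evolve along a random future whose transition probabilities are bounded below by a fixed constant.

\begin{lemma}\label{l:recurrence}
Let $\beta>0$. If $k$ is large enough, there are $E_*,\delta,C>0$ such that the following holds for every initial state with finite excess $E$. The probability that the excess exceeds $E_*$ at all times $1,\dots,j$ is at most $Ce^{\delta(E-\beta j)}$.
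\end{lemma}

\begin{proof}
\emph{Step 1: Wronskians.} Let $\zeta_1,\dots,\zeta_d$ be $C^d$ functions on an open set. We recall that, on some smaller open set, either they are linearly dependent or their $(d-1)$-jets are independent at each point.

To see this, let $K_l(\xi)\subset\R^d$ be the space of relations between the $l$-jets, with $K_{-1}=\R^d$. Shrink the open set so that these spaces have constant dimensions for $l<d$. If $K_{d-1}\ne0$, then $K_l=K_{l+1}\ne0$ for some $l\le d-2$. Differentiating the relations shows that the derivatives of a $C^1$ section of $K_l$ lie in $K_l$. Hence $K_l$ is locally constant, which gives a linear relation.

\emph{Step 2: a finite family of rules.} Equip each $\mc V_i$ with an Auerbach basis for $\|\cdot\|_k$, that is, a basis of unit vectors whose coordinate forms have norm $1$. A state then gives a point of the space of pasts and tuples in the unit ball of $W^{k,\infty}$. This space is compact for the $C^{k-1}$ topology. Take any of its points, and apply Step 1 to the two tuples in turn, inside the interior of $\Lambda_y$. Every open subset of $\Lambda_y$ contains some $\iota_{y,u}(\B)$. So there is a non-empty path $u$ for which one of the following holds.

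(a) After reading $u$, both tuples have independent jets at every point of $\B$. Then all nearby states have bounded excess after reading $u$. For these states, the rule is to read $|u|$ edges.

(b) After reading $u$, a non-trivial combination of one tuple vanishes on $\B$. For a nearby state, the same combination $\zeta$ has $\|\zeta\|_k\asymp1$, while $\|\zeta^u\|_{k-1}$ is as small as we wish. Given $m$, we can thus shrink the neighbourhood so that \eqref{e:upper} gives
\[
\|\zeta^{uu'}\|_k\le C_{k,u}\,e^{C_0m}2^{-km}\|\zeta\|_k\qquad\text{for all paths $u'$ of length }m.
\]
Use \eqref{e:upper} in the other directions, and \eqref{e:lower} for the jets. We see that reading $uu'$ increases the excess by at most $C_{k,u}+(C_1-k\log2)m$, where $C_1$ does not depend on $k$. Fix $k$ so that $k\log2\ge C_1+\beta+1$. The rule is to read $|u|$ edges, and $m$ more if these edges form $u$.

Let $X$ be the increase of the excess plus $\beta$ times the number of edges read. In both cases $X\le C_{k,u}$. In case (b), we have $X\le C_{k,u}-m$ with probability at least $c^{|u|}$. We choose $m$ so that $c^{|u|}m>2C_{k,u}$, and then $\E e^{\delta X}\le1$ for small $\delta$. In case (a), $\E(e^{\delta X};\ u\text{ is not read})\le1$ for small $\delta$.

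\emph{Step 3: conclusion.} Extract a finite cover by these neighbourhoods. This gives a common $\delta$, a bound $E_*$ for the excess in case (a), and a bound on the number of edges read by a rule. Apply the rules successively. The process $\exp(\delta(\text{excess}+\beta\cdot\text{time}))$, set to zero once a rule ends with excess at most $E_*$, is a non-negative supermartingale. Since the excess is non-negative, the maximal inequality gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{p:renewal}}
\emph{Step 1: approximation.} Let $y_0$ be any past preceding $w$, and let $x_0\in[w]$. By \eqref{e:cross},
\[
D(y,x)=D(y,x_0)\,[y_0,y;x_0,x]\,[y_0,y^i;x_0,x]^{-1}.
\]
Write $w=w'w''$ with $|w'|=\lfloor n/2\rfloor$, and work in the chart of $y_0w'$. For $x\in[w]$, set $\xi:=\chi_{y_0w'}(\sigma^{|w'|}x)$. Each bracket above is conjugate, by an element independent of $x$, to a holonomy $\Delta(p;q,q')$. Here $q'=(\xi,0,0)$, the points $p,q$ do not depend on $x$, and the three points are within $e^{-cn}$ of each other.

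Replace $W^s(q')$ by its Taylor polynomial of degree $m_1$. This changes $\Delta$ by $O(e^{-cm_1n})$. By the implicit function theorem, the result is a uniformly smooth function of $(\xi,J_{y_0w'}(\xi))$. This argument varies in an exponentially small set, so we may in turn use a Taylor polynomial of degree $m_2$.

Choose $m_1$, then $m_2$, large in terms of $A$. Let $V$ be the space of polynomial row vectors $\zeta$ of degree at most $m_2$, realized as the functions $x\mapsto(\zeta\TT_{y_0w'})(\xi)$. Then (i) holds, with $\vartheta$ given by the H\"older exponents of $\chi_y$ and $\TT_y$. Nothing so far depends on $k$, and the constants are uniform in $y_0$.

\emph{Step 2: relations.} The components of $\TT_y$ may satisfy linear relations with smooth coefficients, which must be factored out. Given $k$, let $r\ge0$ be the largest integer with the following property: for some $y$, a non-empty open subset of $\Lambda_y$ carries a $W^{k,\infty}$ field of $r$-planes of row vectors annihilating $\TT_y$. After reading a suitable path, we get a past $y_*$ for which such a field is defined on all of $\B$. Represent it by a nowhere vanishing decomposable $r$-vector $\Omega$ of class $W^{k,\infty}$, with $\Omega=1$ if $r=0$.

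Apply Step 1 with $y_0:=y_*e$, where the edge $e$ joins $y_*$ to $w$. Write $\zeta_f$ for the polynomial corresponding to $f\in V$. At time $n$, consider the state with past $y_0w$ and
\[
\mc V_1:=\R\,\Omega^{ew},\qquad\mc V_2:=\big\{(\zeta_f^{w''}\wedge\Omega^{ew},\ \eps f\otimes\Omega^{ew})\ \big|\ f\in V\big\}.
\]
By \eqref{e:upper} and \eqref{e:lower}, and thanks to the term $\eps f$, its excess is at most $C_2n+C_k$. As $r$ takes boundedly many values, $C_2$ does not depend on $k$, and we may fix $k$ so that Lemma \ref{l:recurrence} applies with $\beta=2C_2$. Let $n_0<n_1<\cdots$ be the successive times $j\ge n$ at which the excess is at most $E_*$. The lemma gives (ii).

\emph{Step 3: comparison of norms.} Let $y,\Omega,\zeta_f$ now denote the past and the transported sections at time $j$. Set
\[
\mc N_j(f):=\|(\zeta_f\wedge\Omega,\ \eps f\otimes\Omega)\|_k\,/\,\|\Omega\|_k .
\]
At $j=n_l$, the numerator is bounded by a constant times its jet of order $\dim V-1$ at any point. Hence \eqref{e:upper} and \eqref{e:lower} give $\mc N_{n_l}\le e^{Cd_l}\mc N_{n_{l+1}}$. So (iii) will follow if we show that, at the times $j=n_l$,
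\begin{equation}\label{e:compare}
|f|_j+[f]_j+\eps\|f\|\le C\mc N_j(f)\le C'(|f|_j+\eps\|f\|).
\end{equation}

Normalize $\|\Omega\|_k=1$. Then $|\Omega|\ge e^{-E_*}$ on $\B$. Let $\zeta^\perp$ be the component of $\zeta_f$ orthogonal to the plane field of $\Omega$. We have $\|\zeta^\perp\|_k\le C\|\zeta_f\wedge\Omega\|_k$, and $f$ is represented on $[x]_j$ by $\zeta^\perp\TT_y$. This gives the first inequality.

If the second one failed, there would be a sequence of such data with $\mc N_j(f)=1$ and $|f|_j+\eps\|f\|\to0$. Extract limits of $y,\Omega,\zeta^\perp$, the last two in $C^{k-1}$. These limits are of class $W^{k,\infty}$, the plane field of $\Omega$ annihilates $\TT_y$, and $\zeta^\perp\TT_y=0$ on $\Lambda_y$. By maximality of $r$, the limit $\zeta^\perp$ vanishes on the interior of $\Lambda_y$. At an interior point, the jets of $(\zeta_f\wedge\Omega,\eps f\otimes\Omega)$ therefore tend to zero. This contradicts $\ex(\mc V_2)\le E_*$, and \eqref{e:compare} is proved. \qed

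\subsection{Sublevel sets}
\begin{lemma}\label{l:sublevel}
For each $A>0$ there are $C,c>0$ with the following property. Let $H:=\sup_{f\in\mc G'}|f|$ for a subfamily $\mc G'\subset\mc G$, and let $r\ge e^{-An}$. Then
\[
\nu^+\{x\mid H(x)\le r/2\text{ and }|H|_{3n}>r\}\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{p:renewal}, with $A+1$, on each cylinder of length $n$. Suppose that $|H|_{n_l}>r$. Choose $f_0\in\mc G'$ with $|f_0|_{n_l}>r$, and let $f\in V$ approximate it. By (iii), $[f]_{n_l}\le C|f|_{n_l}$. So, for a fixed $m$, we have $H>r/2$ on some subcylinder of $[x]_{n_l}$ of length $n_l+m$. The conditional probability of this subcylinder is bounded below.

A point of the set in the statement must avoid such a subcylinder whenever $n_l\le3n$. By (ii), outside a set of measure $O(e^{-cn})$, there are at least $cn$ such indices $l$. We use those which are multiples of $m$.
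\end{proof}

\section{Proof of main results}\label{s:proof}

\subsection{Estimates on the resolvent}
Let $\rho$ be an irreducible unitary representation of $G$ and $\lambda\in\R$. Define a representation of $\GG$ and its \emph{frequency} by
\[
\rr(t,g):=e^{i\lambda t}\rho(g),\qquad b:=\|d\rr|_{\mf h}\|\le C(|\lambda|+|\rho|).
\]
For each vertex, let $K:L^2(\nu^-)\to L^2(\nu^+)$ be the operator on vector-valued functions given by
\[
K\Psi(x):=\int\rr(D(y,x))^{-1}\Psi(y)\,d\nu^-(y).
\]
The following is the key estimate. Its proof is postponed to \S\S\ref{s:hf1}--\ref{s:hf2}.

\begin{theorem}\label{t:K}
There are $C,\kappa>0$ such that $\|K\|\le Cb^{-\kappa}$ for all $(\lambda,\rho)$.
\end{theorem}

Fix $\theta<1$ such that all our symbolic data are Lipschitz for the $\theta$-metric. Write $[f]$ for the corresponding seminorm, taken at each vertex separately, and $\|f\|_\theta:=\|f\|_\infty+[f]$. If the kernel of $K$ is multiplied by a matrix-valued amplitude $\mathsf m(y,x)$, the resulting operator $K_{\mathsf m}$ satisfies
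\begin{equation}\label{e:amplitude}
\|K_{\mathsf m}\|\le C\|\mathsf m\|_\theta\|K\|^c .
\end{equation}
Indeed, freezing $\mathsf m$ on products of cylinders of length $j$ gives the bound $C\|\mathsf m\|_\theta(\theta^j+e^{Cj}\|K\|)$, and we optimize in $j$.

Let $\mathsf p(ex)$ be the conditional probability of the edge $e$ given the future $x$. For $s\in\mathbb C$ with $\operatorname{Im}s=\lambda$, define
\[
\LL f(x)=\LL_{s,\rho}f(x):=\sum_e\mathsf p(ex)\,e^{-s\tau(ex)}\rho(g(ex))^{-1}f(ex).
\]
Let $\LL_0$ be the untwisted operator. It has a spectral gap for $\|\cdot\|_\theta$. Since $\log D$ takes values in $\mf h$, formula \eqref{e:factor} gives, for $|\re s|\le1$,
\begin{equation}\label{e:LY}
[\LL^nf]\le Ce^{Cn|\re s|}\big(\theta^n[f]+(1+b)\|f\|_\infty\big).
\end{equation}
Here and below, the constants do not depend on $\rho$.

\begin{proposition}\label{p:high}
There are $b_0,c,C>0$ such that $\|(1-\LL)^{-1}\|_\theta\le b^C$ for $b\ge b_0$ and $|\re s|\le c$.
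\end{proposition}

\begin{proof}
Use the norm $\|f\|_\infty+[f]/b$, and let $f$ have norm $1$. Take $n=\lceil C_1\log b\rceil$ with $C_1$ large. In the sum defining $\LL^nf(x)$, apply \eqref{e:factor}. Then replace $f(wx)$ by $f(wx^i)$, and $y^{i'}w$ by an arbitrary past ending in $w$. We obtain
\[
\LL^nf=K_{\mathsf m}\Psi+O(e^{Cn|\re s|}b^{-1}),\qquad\|\Psi\|_\infty\le e^{Cn|\re s|}.
\]
The amplitude $\mathsf m$ is the conditional density of $\nu$ times the factor due to $\re s$, so $\|\mathsf m\|_\theta\le C$. By Theorem \ref{t:K} and \eqref{e:amplitude}, $\|\LL^nf\|_2\le Ce^{Cn|\re s|}b^{-c}$.

Next, $|\LL^{2n}f|\le e^{Cn|\re s|}\LL_0^n|\LL^nf|$. The spectral gap of $\LL_0$ and \eqref{e:LY} then give a bound of the same form for $\|\LL^{2n}f\|_\infty$. By \eqref{e:LY} again, $\LL^{3n}$ has norm at most $Ce^{Cn|\re s|}b^{-c}$. This is at most $1/2$ if $|\re s|$ is small and $b$ is large, and we sum the Neumann series.
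\end{proof}

We turn to bounded frequencies, where the flat directions appear.

\begin{lemma}\label{l:quasimode}
Let $s=i\lambda$ and $b\le b_0$. Assume that $\|f\|_\theta=1$ and $\|(1-\LL)f\|_\theta\le\eps$, with $\eps$ small. Then $b\le C\sqrt\eps$. Moreover, there is a unit vector $v$ such that $|\rr(\cc_l(x))v-v|\le C\sqrt\eps$ for every short sequence $x$, of period $l$.
\end{lemma}

\begin{proof}
\emph{Step 1: $\|K\|\le1-cb^2$.} The restriction $\rho|_S$ is isotypic, and $d\rr|_{\mf a_1}=i\eta$ is scalar. If $\rho|_S$ is trivial, then $K$ is a scalar operator, and $\|K\|^4$ is at most the mean of $\cos\eta(\log[y_0,y;x_0,x])$. For $\eta\ne0$, the argument of the cosine takes all values in a non-trivial interval, by Corollary \ref{c:seed}. The bound follows from Taylor's formula for small $\eta$, and from compactness otherwise.

If $\rho|_S$ is non-trivial, there are finitely many possible types, and $\eta$ is bounded. So it suffices to exclude $\|K\|=1$. In that case, as $K$ is compact, there are continuous functions $\Psi,\Psi'$ of norm $1$ at every point such that $\rr(D(y,x))\Psi'(x)=\Psi(y)$. All the holonomies \eqref{e:cross} then fix $\Psi'(x_0)$. By Corollary \ref{c:seed} and \eqref{e:fix}, for a suitable $(y_0,x_0)$ their $S$-components generate a dense subgroup of $S$. Hence $S$ preserves a line, which is impossible.

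\emph{Step 2: $f$ is almost locally constant.} We have $\|h\|_\infty\le\theta^j[h]+C_j\|h\|_2$ for all $j$. Together with \eqref{e:LY}, this gives
\begin{equation}\label{e:apriori}
\|h\|_\theta\le C\big(\|(1-\LL)h\|_\theta+\|h\|_2\big).
\end{equation}
In particular $\|f\|_2\ge c$. Also, $\|\rr(\cc)^{-1}f-f\circ\sigma\|_2^2=2\re\langle(1-\LL)f,f\rangle\le2\eps$. Iterate this $m$ times and use \eqref{e:factor} as in the previous proof. We find a function $\Psi$ of the past such that
\[
\|\Psi(y)-\rr(D(y,x))f(x)\|_{L^2(\nu^-\otimes\nu^+)}\le CE,\qquad E:=m\sqrt\eps+\theta^m([f]+b),
\]
with $C$ independent of $m$. Expanding the square and using Step 1, we get $b\le CE$.

Let $\bar f$ be the average of $f$ on each $\Sigma_i^+$. Since $\rr(D)=1+O(b)$, we have $\|f-\bar f\|_2\le CE$. So $h:=\rr(\cc)^{-1}\bar f-\bar f\circ\sigma$ is $O(E)$ in $L^2$. Its seminorm on each cylinder of length one is $O(b)$, hence $\|h\|_\theta\le CE$. As $(\LL-1)\bar f=\LL_0h$, we may apply \eqref{e:apriori} to $f-\bar f$ and obtain $[f]\le CE$.

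Therefore $E\le m\sqrt\eps+C\theta^mE$. Fixing $m$ large gives $E\le C\sqrt\eps$. We take for $v$ the normalized value of $\bar f$ at $i_0$, and use $\|h\|_\infty\le C\sqrt\eps$.
\end{proof}

\begin{proposition}\label{p:low}
For $b\le b_0$, set $\eps(\lambda,\rho):=\inf\{\|(1-\LL_{i\lambda,\rho})f\|_\theta\mid\|f\|_\theta=1\}$. Then:
\begin{enumerate}
\item[(i)] $\eps(\lambda,\rho)\ge cb^2$.
\item[(ii)] If $\dim\rho\ge2$, then $\eps(\lambda,\rho)\ge c\gamma(2|\rho|)$.
\item[(iii)] If $\mc E$ is Diophantine, $\dim\rho=1$ and $|\lambda|+|\rho|\ge\delta>0$, then $\eps(\lambda,\rho)\ge c_\delta(1+|\lambda|+|\rho|)^{-C}$.
\end{enumerate}
If $\eps(\lambda,\rho)>0$, then $\|(1-\LL_{s,\rho})^{-1}\|_\theta\le2/\eps(\lambda,\rho)$ for $|\re s|\le c\,\eps(\lambda,\rho)$.
\end{proposition}

\begin{proof}
By \eqref{e:LY}, the operator $1-\LL_{i\lambda,\rho}$ is Fredholm of index zero. Also $\|\LL_{s,\rho}-\LL_{i\lambda,\rho}\|_\theta\le C|\re s|$. This gives the last claim. Item (i) is contained in Lemma \ref{l:quasimode}. Let $\eps$ and $v$ be as in that lemma.

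(ii) If $\rho|_S$ is non-trivial, then $b\ge c$ and we use (i). Otherwise $N$ acts by scalars, so $\rho\otimes\bar\rho$ is a representation of $Q$. Its only invariant vectors are the multiples of the identity, and its irreducible components have highest weights of norm at most $2|\rho|$.

By Lemma \ref{l:index}, the images of the elements $\cc_l(x)$ generate a subgroup $\Gamma_0$ of finite index $I$ in $\Gamma$. It is still dense in $Q$. Its generators move the orthogonal projector $\Pi$ onto $\mathbb Cv$ by $O(\sqrt\eps)$. If $\dim\rho<4I^2$, there are finitely many possibilities for $\rho\otimes\bar\rho$, so density gives $\eps\ge c$. Otherwise, sum the translates of $\Pi$ over representatives of $\Gamma/\Gamma_0$. The elements of $\mc S$ move this sum by $O(\sqrt\eps)$. Its Hilbert--Schmidt norm is at least $1$, and that of its scalar part is $I/\sqrt{\dim\rho}\le1/2$. Hence $\gamma(2|\rho|)\le C\eps$.

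(iii) Here $d\rr=i\eta$ with $\eta\in\mf a^*$. Since $b\le C\sqrt\eps$, we have $\eta=\eta_0+O(\sqrt\eps)$ for some $\eta_0\in\mf a_0^*$. Consider loops in $P$ of the form $u\mapsto p\cdot\exp(u\xi)$, $0\le u\le1$, of two kinds. In the first, $p=\pp(z)$ for a short sequence $z$, and $\exp\xi=\cc_l(z)$. In the second, $\xi$ runs through a basis of the kernel of $\exp$ in $\mf z$. By Lemma \ref{l:index} and the homotopy sequence of $P\to M$, these finitely many loops span $H_1(P;\mathbb Q)$.

The period of $\eta_0\omega$ on such a loop is $\eta_0(\xi)$, and $e^{i\eta(\xi)}=1+O(\sqrt\eps)$. So, for a fixed integer $I'$, the class $\frac{I'}{2\pi}[\eta_0\omega]\in\mc E$ is within $O(\sqrt\eps)$ of some $m\in H^1(P;\Z)$. If $\eps$ is small in terms of $\delta$, then $0<|m|\le C(1+|\eta|)$. The Diophantine condition concludes the proof.
\end{proof}

It remains to consider the trivial representation near $s=0$. There $(1-\LL_s)^{-1}$ is meromorphic with a simple pole at $0$, because the leading eigenvalue of $\LL_s$ is $1-s\int\tau\,d\nu+O(s^2)$.

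\subsection{Upper bounds on correlations}
We use the Laplace transform, as in \cite{Pol,Dol98}. Let $f_1,f_2$ be smooth with zero mean. Let $\phi$ be a smooth function equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Set
\[
\tilde f_j(z,t,g'):=\big(\phi(t)-\phi(t-\tau(z))\big)f_j(\pp(z)\cdot(t,g')).
\]
The cut-offs form a partition of unity along orbits. Hence, up to the factor $\int\tau\,d\nu$, the correlation $\Cor_t(\bar f_1,f_2)$ equals
\[
\sum_{n\in\Z}\int\overline{\tilde f_1(\sigma^nz,\,t'+t-\tau_n,\,g_n^{-1}g')}\;\tilde f_2(z,t',g')\,d\nu\,dt'\,dg' .
\]
For large $t$, only the terms $n\ge0$ contribute. By Plancherel's formula on $G$, their sum is $\sum_\rho(\dim\rho)\,\mc C_\rho(t)$, where for $\re s>0$ the Laplace transform of $\mc C_\rho$ is
\[
\widehat{\mc C}_\rho(s)=\sum_{n\ge0}\int\big\langle e^{-s\tau_n}\rho(g_n)^{-1}h_2,\ h_1\circ\sigma^n\big\rangle_{\rm HS}\,d\nu .
\]
Here $h_1:=\int e^{-\bar st}\tilde f_1\,\rho(g')\,dt\,dg'$ and $h_2:=\int e^{st}\tilde f_2\,\rho(g')\,dt\,dg'$.

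Write $h_1=\sum_{m\ge0}h_1^m$, where $h_1^m$ depends only on the coordinates of index at least $-m$, and $\|h_1^m\|_\infty\le C\theta^m\|h_1\|_\theta$. The terms with $n<m$ form an absolutely convergent series for small $|\re s|$. For fixed $m$, the terms with $n\ge m$ add up to
\[
\int\big\langle e^{-s\tau_m}\rho(g_m)^{-1}(1-\LL_{s,\rho})^{-1}\E(h_2\mid x),\ h_1^m\circ\sigma^m\big\rangle_{\rm HS}\,d\nu .
\]
So $\widehat{\mc C}_\rho$ continues, together with the resolvent, into a fixed strip $|\re s|\le c$. Integrating by parts in $t$ and $g'$ gives, for every even $r$,
\begin{equation}\label{e:laplace}
|\widehat{\mc C}_\rho(s)|\le C_r(1+|s|+|\rho|)^{C-r}\big(1+\|(1-\LL_{s,\rho})^{-1}\|_\theta\big)\|f_1\|_{C^{r+1}}\|f_2\|_{C^{r+1}} .
\end{equation}
For trivial $\rho$, the residue at $0$ is the Ces\`aro limit of $\mc C_\rho$, which is zero because $\varphi$ is ergodic. So $\widehat{\mc C}_\rho$ is holomorphic near $0$, and is bounded there by the maximum principle.

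\begin{proof}[Proof of Theorem \ref{t:flat} and of the upper bounds in Theorem \ref{t:main}]
Assume $(\mathrm{Gap}_A)$, which always holds for $A=2$. For $\dim\rho\ge2$, Propositions \ref{p:high} and \ref{p:low} allow us to invert the Laplace transform on the line $\re s=-c\log^{-A}(2+|\rho|)$. By \eqref{e:laplace}, for functions in the unit ball of $C^{r+1}$ with $r$ large, these representations contribute at most
\[
C\sum_\rho(1+|\rho|)^{C-r}\exp\big(-ct\log^{-A}(2+|\rho|)\big)\le Ce^{-c't^{1/(1+A)}} .
\]
To see the last inequality, split the sum at $\log|\rho|=t^{1/(1+A)}$. The one-dimensional representations contribute the correlation of the $[G,G]$-averages. A bilinear form which is bounded on $C^0$, and is $O(e^{-ct^\kappa})$ on $C^{r+1}$, is $O(e^{-ct^\kappa})$ on H\"older functions by mollification. This proves Theorem \ref{t:main}(iii).

Now assume linear independence, so that $\mf h=\R\oplus\mf z\oplus\mf s$. Then $b\ge c$ if $\rho|_N$ is non-trivial, and $b\asymp|\lambda|$ if $\rho$ is trivial. By Propositions \ref{p:high} and \ref{p:low}(i), for all these $\rho$ we may invert on a fixed line $\re s=-c$. Their total contribution is $O(e^{-ct})$. This proves the first claim of Theorem \ref{t:flat}. These representations include all the characters of $G$, so we also obtain the second claim, and the first half of Theorem \ref{t:main}(i).

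Finally, assume only that $\mc E$ is Diophantine, and let $\rho$ be a character. By Propositions \ref{p:high} and \ref{p:low}(iii), $\widehat{\mc C}_\rho$ is holomorphic in the region $|\re s|\le c(1+|\lambda|+|\rho|)^{-C}$, and the resolvent is polynomially bounded there, away from its pole. Cauchy's formula and \eqref{e:laplace} bound $\partial_\lambda^k\widehat{\mc C}_\rho(i\lambda)$ by $C_{k,r}(1+|\lambda|+|\rho|)^{C(k+1)-r}$. We invert on the imaginary axis, integrate by parts $k$ times, and take $r$ large. Thus $\psi$ is rapid mixing.
\end{proof}

\subsection{Lower bounds on correlations}
\begin{proof}[End of the proof of Theorem \ref{t:main}]
Let $m\in H^1(P;\Z)\setminus\{0\}$ satisfy $\dist(m,\mc E)\le\delta$, with $\delta>0$ small. Then $m$ is represented by $\eta\omega+h$, where $\eta\in\mf a_0^*$, $|\eta|\asymp|m|$, and $h=O(\delta)$ is harmonic. The function
\[
f:=\exp\Big(2\pi i\int(\eta\omega+h)\Big)
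\]
is well defined and $C^1$, with $|f|=1$ and $|df|\le C|m|$. For a unit vector $\xi\in\mf a$, we have $\xi f=2\pi i(\eta(\xi)+O(\delta))f$. Integrating against $\mu$ gives $\int f\,d\mu=O(\delta)$. Taking for $\xi$ the flow direction shows that $f\circ\psi_t$ is within $O(\delta t)$ of a unimodular multiple of $f$. Mollify $f$ at scale $c/|m|$. We obtain
\begin{equation}\label{e:slow}
\|\Cor_t\|_{C^r\times C^r}\ge c_r|m|^{-2r}\qquad\text{for }t=c/\delta .
\end{equation}

If $\psi$ is rapid mixing, the left-hand side is $O(1/t)$ for some $r$. Hence $\delta\ge c|m|^{-2r}$, and $\mc E$ is Diophantine. If $\mc E\ne0$, apply Dirichlet's theorem to a non-zero vector of $\mc E$. It gives infinitely many $m$ for which we may take $\delta=C|m|^{-1/b_1(P)}$. Then \eqref{e:slow} is the second half of Item (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Choose a closed hyperbolic surface whose fundamental group surjects onto $\Gamma$. Pull the associated flat $Q$-bundle back to the unit tangent bundle, and let $\psi$ be the parallel transport along geodesics. Its dynamical connection is the flat one, and $\psi$ is ergodic since $\Gamma$ is dense \cite[\S4.2]{CL}. Here $a=0$ and $d\alpha\ne0$, so Theorem \ref{t:flat} gives one implication.

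Conversely, assume decay with exponent $1/(1+A)$. We may suppose that $\gamma(R)$ is small. Let $\rho$ and $v$ realize it. Using a partition of unity, we build from $v$ a section of the associated flat vector bundle over the surface, with Rayleigh quotient $O(\gamma(R))$. So the connection Laplacian has an eigensection $u$, with $\|u\|_2=1$ and eigenvalue $s(1-s)$, where $0\le s\le C\gamma(R)$.

View $u$ as an equivariant vector-valued function on $P$. It has $O(R^C)$ components $u_j$. They have zero mean, and $C^1$ norm $O(R)$ by elliptic regularity. The mean value property on hyperbolic circles gives
\[
\sum_j\Cor_t(u_j,\bar u_j)=\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\phi)^{-s}\,d\phi\ge e^{-st}.
\]
Therefore $e^{-st}\le CR^C\exp(-ct^{1/(1+A)})$. Take $t=(C'\log R)^{1+A}$ with $C'$ large. We get $st\ge\log R$, which is $(\mathrm{Gap}_A)$.
\end{proof}

Corollary \ref{c:conj} follows from Theorems \ref{t:flat} and \ref{t:sharp} with $A=0$.

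\section{High-frequency estimates I. Characters}\label{s:hf1}

We are left with Theorem \ref{t:K}, and we begin with scalar phases. Let $\eta\in\mf a_1^*$ be a unit form, and set $\Phi_y(x):=\eta(\log D(y,x))$.

\begin{proposition}\label{p:abelian}
The operator from $L^2(\nu^-)$ to $L^2(\nu^+)$ with kernel $e^{-ib\Phi_y(x)}$ has norm at most $Cb^{-\kappa}$, uniformly in $\eta$ and $b>0$.
\end{proposition}

The idea is that the phases for which there is little cancellation form a sparse subset of $V$, whereas the phases $\Phi_y$ are spread out.

\subsection{Resonant times}
Fix $\eps_0\in(0,1/100)$. For a real function $f$ on $[w]$ and $j\ge n=|w|$, set
\[
u_j(f):=\sup\big\{|\E(e^{if}\chi\mid[x]_j)|\ \big|\ |\chi|_j\le1,\ [\chi]_j\le\eps_0\big\}.
\]
An admissible $\chi$ remains admissible on subcylinders. So $u_j$ is a submartingale with values in $[0,1]$. Given an integer $m$ and $\kappa_0>0$, we say that $j$ is \emph{resonant} for $f$ along $x$ if
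\[
u_j^2>(1-\kappa_0)\,\E(u_{j+m}^2\mid[x]_j).
\]

\begin{lemma}\label{l:resonant}
We can choose $m$ and $\kappa_0$, depending on $\eps_0$ and $\vartheta$, so that the following holds.
\begin{enumerate}
\item[(i)] If $j$ is resonant for $f$ and for $f'$, and $[f'-f]_j\le1$, then $\osc_j(f'-f)\le4\eps_0$.
\item[(ii)] If $\mc R$ is the number of non-resonant times for $f$ in an interval $[n,\bar n)$, then
\[
|\E(e^{if}\mid[w])|^2\le m\,\E\big((1-\kappa_0/m)^{\mc R}\mid[w]\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We write $o(1)$ for quantities which are small when $m$ is large and then $\kappa_0$ is small. Put $u^2:=\E(u_{j+m}^2\mid[x]_j)$. Choose an admissible $\chi$ such that $z:=\E(e^{if}\chi\mid[x]_j)$ satisfies $|z|^2>(1-\kappa_0)u^2$. For each subcylinder $I$ of length $j+m$, pick $x_I\in I$ and set $z_I:=\E(e^{if}\chi\mid I)$.

We have $|z_I|\le u_{j+m}$ on $I$. So the variance of $z_I$ and the mean of $u_{j+m}^2-|z_I|^2$ are both at most $\kappa_0u^2$. Each $I$ has conditional probability at least $c^m$. Hence $z_I=(1+o(1))z$ and $u_{j+m}=(1+o(1))|z|$ on every $I$.

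On $I$, the function $\chi-\chi(x_I)$ is $\vartheta^m$ times an admissible one. Therefore
\[
\chi(x_I)\,\E(e^{if}\mid I)=(1+o(1))z,\qquad|\chi(x_I)|=1-o(1).
\]
The same holds for $f'$, with some $\chi'$ and $z'$. Set $h:=f'-f$. On $I$, the function $e^{ih}-e^{ih(x_I)}$ is $\vartheta^m/\eps_0$ times an admissible one, so $\E(e^{if'}\mid I)=(1+o(1))e^{ih(x_I)}\E(e^{if}\mid I)$. It follows that
\[
e^{ih(x_I)}=(1+o(1))\,\frac{z'}{z}\,\frac{\chi(x_I)}{\chi'(x_I)} .
\]
Both $\chi$ and $\chi'$ oscillate by at most $\eps_0$, and $\osc_jh\le1$. Hence $\osc_jh\le4\eps_0$.

(ii) Set $Y_j:=\sum_{l=0}^{m-1}\E(u_{j+l}^2\mid[x]_j)$, so that $u_j^2\le Y_j\le m$. The difference
\[
\E(Y_{j+1}\mid[x]_j)-Y_j=\E(u_{j+m}^2\mid[x]_j)-u_j^2
\]
is non-negative. It is at least $(\kappa_0/m)\E(Y_{j+1}\mid[x]_j)$ when $j$ is not resonant. We iterate from $j=n$ to $j=\bar n-1$.
\end{proof}

\subsection{Proof of Proposition \ref{p:abelian}}
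\emph{Step 1: the phases are spread out.} Suppose that the first $2n$ edges of $x$ contain $w_*$, and fix a past $y''$. Apply Corollary \ref{c:seed} to $[y]_{3n}\times[x]_{2n}$. It shows that the function $y\mapsto\osc_{2n}(\Phi_y-\Phi_{y''})$ exceeds $\frac12e^{-5A_2n}$ somewhere in each cylinder of length $3n$. This function is a supremum of the kind considered in Lemma \ref{l:sublevel}, for pasts. With $A_3:=5A_2+1$, we get $c_0>0$ such that
\begin{equation}\label{e:spread}
\nu^-\{y\mid\osc_{2n}(\Phi_y-\Phi_{y''})\le e^{-A_3n}\}\le Ce^{-c_0n}.
\end{equation}

\emph{Step 2: reduction to $V$.} Let $n:=\lfloor(\log b)/(A_3+1)\rfloor$, and apply Proposition \ref{p:renewal} with $A=A_3+2$. Then $b\eps=O(e^{-n})$. Fix a past $y'$ and a path $w$ of length $n$. Choose $f_y\in V$, measurably in $y$, such that $\|f_y\|\le Cb$ and $f_y=b(\Phi_y-\Phi_{y'})+O(e^{-n})$ on $[w]$. Let $K$ be our operator. Since $\|K\|^4\le\|K^*K\|_{\rm HS}^2$, it suffices to show, uniformly in $y'$, that
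\begin{equation}\label{e:goal}
\sum_w\nu^+([w])\int|\E(e^{if_y}\mid[w])|^2\,d\nu^-(y)\le Ce^{-cn}.
\end{equation}

Along a future $x\in[w]$, define norms on $V$ by $\|f\|_{(l)}:=\osc_{n_l}f+\eps\|f\|$. Proposition \ref{p:renewal}(iii), applied to $f-f(x)$, gives
\begin{equation}\label{e:step}
[f]_{n_l}+\|f\|_{(l)}\le e^{C_3d_l}\|f\|_{(l+1)} .
\end{equation}
Let $\bar n:=C_4n$, and let $\bar l\le\bar n$ be the first index with $n_{\bar l}\ge\bar n$. If the integer $C_4$ is large, Proposition \ref{p:renewal}(i) gives $\|f_y\|_{(\bar l)}=O(e^{-n})$ for all $y$.

Let $\delta>0$ be small compared with $c_0$. By Proposition \ref{p:renewal}(ii) and the exponential Markov inequality, there is $L\ge1$ with the following property. Outside a set of futures of measure $O(e^{-cn})$, we have
\begin{equation}\label{e:good}
n_0\le2n,\qquad\text{the first $2n$ edges contain }w_*,\qquad\sum_{l<\bar l,\ d_l>L}d_l\le\delta n .
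\end{equation}
Set $\eps_0:=e^{-C_3L}/200$, and choose $m,\kappa_0$ by Lemma \ref{l:resonant}.

\emph{Step 3: counting exceptional phases.} Fix $x$ satisfying \eqref{e:good}. Call $y$ \emph{exceptional} if $f_y$ has at most $\delta'n$ non-resonant times in $[n,\bar n)$. Sort the exceptional pasts according to the set of these times. If $\delta'\le\delta/L$ is small enough, there are at most $e^{\delta n}$ classes.

Fix a class. By descending induction on $l$, we partition it into pieces on which $y\mapsto f_y$ has diameter at most $5\eps_0$ for $\|\cdot\|_{(l)}$. For $l=\bar l$, one piece suffices. Consider a piece at level $l+1$.
\begin{itemize}
\item Suppose that $d_l\le L$ and that $n_l$ is resonant for the class. By \eqref{e:step}, the differences $h$ of its phases satisfy $[h]_{n_l}\le1$. Lemma \ref{l:resonant}(i) then gives $\|h\|_{(l)}\le4\eps_0+O(e^{-n})\le5\eps_0$. The piece need not be divided.
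\item Otherwise, by \eqref{e:step}, it can be divided into at most $(5e^{C_3d_l})^{\dim V}$ pieces.
\end{itemize}
The gaps $d_l$ of the second kind add up to at most $\delta n+L\delta'n\le2\delta n$. So at level $0$, all the classes together contain at most $e^{C\delta n}$ pieces, where $C$ does not depend on $\delta$.

Since $n_0\le2n$, two pasts $y,y''$ in one piece satisfy $\osc_{2n}(\Phi_y-\Phi_{y''})\le1/b\le e^{-A_3n}$. By \eqref{e:spread}, the exceptional pasts have measure at most $Ce^{(C\delta-c_0)n}\le Ce^{-c_0n/2}$.

\emph{Step 4: conclusion.} By Lemma \ref{l:resonant}(ii) and Fubini's theorem, the left-hand side of \eqref{e:goal} is at most
\[
m\big(Ce^{-cn}+Ce^{-c_0n/2}+(1-\kappa_0/m)^{\delta'n}\big).
\]
This proves \eqref{e:goal}. \qed

\section{High-frequency estimates II. Arbitrary representations}\label{s:hf2}

We now treat the group $S$, following the method of Bourgain and Gamburd \cite{BG}. Set $b_S:=\|d\rho|_{\mf s}\|$. We view $D$ as taking values in $\mf a_1\times S$, and write $D_S$ for its second component.

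\begin{proposition}\label{p:semisimple}
We have $\|K\|\le Cb_S^{-\kappa}$, uniformly in $(\lambda,\rho)$.
\end{proposition}

\subsection{Non-concentration}
Write $X^{(r)}$ for the $r$-neighbourhood of $X\subset S$ in a bi-invariant metric. Call a probability measure $\varsigma$ on $S$ \emph{diffuse}, with constants $C,\kappa_1$, if $\varsigma(gH^{(r)})\le Cr^{\kappa_1}$ for all $r>0$, all $g\in S$, and all proper closed connected subgroups $H$. This property is preserved by inversion, and by convolution with any probability measure.

Given pasts $y,y'$, let $\varsigma_{y,y'}$ be the law on $\mf a_1\times S$ of
\[
D(y,x_1)D(y_1,x_1)^{-1}D(y_1,x_2)D(y',x_2)^{-1},
\]
where $x_1,y_1,x_2$ are independent. The kernel of $(K^*K)^2$ is $\rr(\varsigma_{y,y'})$, so
\begin{equation}\label{e:KK}
\|K\|^4\le\sup_{y,y'}\|\rr(\varsigma_{y,y'})\| .
\end{equation}

\begin{lemma}\label{l:diffuse}
The projections of the measures $\varsigma_{y,y'}$ to $S$ are diffuse, with uniform constants.
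\end{lemma}

\begin{proof}
Condition on $x_2$. By \eqref{e:fix}, it suffices to bound by $Cr^{\kappa_1}$ the probability that $|\Psi(y_1,x_1)|\le r$, where
\[
\Psi(y_1,x_1):=D_S(y,x_1)D_S(y_1,x_1)^{-1}D_S(y_1,x_2)v-v'
\]
and $v,v'\in\W$ are unit vectors.

Suppose that $|\Psi|\le r$ on a rectangle. Then $|D_S(y_1,x_1)v_1(x_1)-v_2(y_1)|\le r$ there, with the unit vectors $v_1(x_1):=D_S(y,x_1)^{-1}v'$ and $v_2(y_1):=D_S(y_1,x_2)v$. So each holonomy \eqref{e:cross} of this rectangle moves $v_1(x_0)$ by at most $4r$. By Corollary \ref{c:seed}, $\sup|\Psi|>\frac14e^{-6A_2n}$ on $[y_1]_{3n}\times[x_1]_{3n}$, unless the corresponding path avoids $w_*$. The latter event has probability $O(e^{-cn})$.

The components of $\Psi$ belong to $\mc G$ as functions of $x_1$, and to its analogue for pasts as functions of $y_1$. Apply Lemma \ref{l:sublevel} first to $y_1\mapsto\sup_{[x_1]_{3n}}|\Psi(y_1,\cdot)|$, and then to $x_1\mapsto|\Psi(y_1,x_1)|$. We find that $|\Psi|>\frac1{16}e^{-6A_2n}$ outside a set of measure $O(e^{-cn})$. Since $n$ is arbitrary, the lemma follows.
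\end{proof}

\subsection{Flattening}
Let $\mc N(X,\delta)$ be the covering number of $X$ at scale $\delta$. Let $\varsigma_\delta$ be the convolution of $\varsigma$ with the normalized indicator function of the $\delta$-ball. We use two known results.

The first is the product theorem of He and de Saxc\'e \cite[Theorem 1.2]{HdS}. There is a neighbourhood $\mc U$ of $1$ in $S$ such that, for each $\kappa_2>0$, there is $\eps_1>0$ with the following property for small $\delta$. Suppose that $X\subset\mc U$ satisfies:
\begin{itemize}
\item $\mc N(X,\delta)\le\delta^{-\dim S+\kappa_2}$;
\item for $r\ge\delta$, the image of $X$ in each quotient by a proper closed connected normal subgroup has covering number at least $\delta^{\eps_1}r^{-\kappa_2}$ at scale $r$;
\item $X$ is not contained in $H^{(\delta^{\eps_1})}$ for any proper closed connected subgroup $H$.
\end{itemize}
Then $\mc N(XXX,\delta)\ge\delta^{-\eps_1}\mc N(X,\delta)$.

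The second is the non-commutative Balog--Szemer\'edi--Gowers theorem \cite{Tao}, in the form used in \cite[proof of Lemma 2.5]{BdS}, which holds in any compact Lie group. Suppose that $\varsigma$ is symmetric and that $\|(\varsigma*\varsigma)_\delta\|_2\ge\delta^\eps\|\varsigma_\delta\|_2$, with $\delta$ small. Then there are $g\in S$ and a symmetric set $\mc H\ni1$ such that $\mc H\mc H$ is covered by $\delta^{-O(\eps)}$ translates of $\mc H$, and
\[
\mc N(\mc H,\delta)\le\delta^{-\dim S-O(\eps)}\|\varsigma_\delta\|_2^{-2},\qquad\varsigma(g\mc H)\ge\delta^{O(\eps)} .
\]

\begin{lemma}\label{l:flatten}
There is an integer $m$, depending only on the constants of diffuseness, such that $\|(\varsigma^{*m})_\delta\|_2\le\delta^{-1/8}$ for all symmetric diffuse $\varsigma$ and all small $\delta$.
\end{lemma}

\begin{proof}
We claim that, for some $\eps>0$, the inequality $\|\varsigma_\delta\|_2>\delta^{-1/8}$ implies $\|(\varsigma*\varsigma)_\delta\|_2<\delta^\eps\|\varsigma_\delta\|_2$. Since $\|\varsigma_\delta\|_2\le C\delta^{-\dim S/2}$, boundedly many applications of the claim prove the lemma.

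If the claim fails, let $\mc H$ be as above, and set $X:=\mc H\mc H\cap\mc U$. Boundedly many left translates of $X$ cover $\mc H$. Hence
\[
\mc N(XXX,\delta)\le\delta^{-O(\eps)}\mc N(X,\delta),\qquad\mc N(X,\delta)\le\delta^{-\dim S+1/4-O(\eps)},
\]
and some translate of $X$ has measure at least $\delta^{O(\eps)}$. By diffuseness, at least $\delta^{O(\eps)}r^{-\kappa_1}$ translates of $H^{(r)}$ are needed to cover $X$, for every proper closed connected $H$. For small $\eps$, this contradicts the product theorem with $\kappa_2=\min(\kappa_1,1/8)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:semisimple}]
We may assume that $b_S$ is large. Let $\check\varsigma_{y,y'}$ be the image of $\varsigma_{y,y'}$ under inversion, and let $\varsigma$ be the projection of $\check\varsigma_{y,y'}*\varsigma_{y,y'}$ to $S$. It is symmetric, and diffuse by Lemma \ref{l:diffuse}. The restriction $\rho|_S$ is a multiple of an irreducible representation whose dimension is at least $cb_S$, by Weyl's formula. Schur's relations thus give $\int_S|\langle\rho(g)v,v\rangle|^2dg\le C/b_S$ for unit vectors $v$.

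Take $\delta:=b_S^{-2}$. Since $\mf a_1$ acts by scalars of modulus one, Lemma \ref{l:flatten} and the Cauchy--Schwarz inequality give
\[
\|\rr(\varsigma_{y,y'})\|^{2m}\le\sup_{|v|=1}\int_S|\langle\rho(g)v,v\rangle|\,d\varsigma^{*m}(g)\le C\delta b_S+C\delta^{-1/8}b_S^{-1/2}\le Cb_S^{-1/4}.
\]
We conclude by \eqref{e:KK}.
\end{proof}

\subsection{Proof of Theorem \ref{t:K}}
Write $d\rr|_{\mf a_1}=i\eta$, so that $b\asymp|\eta|+b_S$. Treat $\rho(D_S)^{-1}$ as an amplitude, of norm $O(1+b_S)$. Proposition \ref{p:abelian} and \eqref{e:amplitude} give $\|K\|\le C(1+b_S)|\eta|^{-c}$ for some $c\in(0,1)$. This proves the theorem when $b_S\le b^{c/2}$. In the remaining range, we apply Proposition \ref{p:semisimple}. \qed

\begin{thebibliography}{HdS21}

\bibitem[BdS16]{BdS} Y. Benoist and N. de Saxc\'e. A spectral gap theorem in simple Lie groups. \emph{Invent. Math.} 205 (2016).

\bibitem[BG08]{BG} J. Bourgain and A. Gamburd. On the spectral gap for finitely-generated subgroups of $\mathrm{SU}(2)$. \emph{Invent. Math.} 171 (2008).

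\bibitem[Bow73]{Bow} R. Bowen. Symbolic dynamics for hyperbolic flows. \emph{Amer. J. Math.} 95 (1973).

\bibitem[BR75]{BR} R. Bowen and D. Ruelle. The ergodic theory of Axiom A flows. \emph{Invent. Math.} 29 (1975).

\bibitem[CL24]{CL} M. Ceki\'c and T. Lefeuvre. Semiclassical analysis on principal bundles. arXiv:2405.14846.

\bibitem[Dol98]{Dol98} D. Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} 147 (1998).

\bibitem[Dol02]{Dol02} D. Dolgopyat. On mixing properties of compact group extensions of hyperbolic systems. \emph{Israel J. Math.} 130 (2002).

\bibitem[DJ18]{DJ} S. Dyatlov and L. Jin. Dolgopyat's method and the fractal uncertainty principle. \emph{Anal. PDE} 11 (2018).

\bibitem[HdS21]{HdS} W. He and N. de Saxc\'e. Sum-product for real Lie groups. \emph{J. Eur. Math. Soc.} 23 (2021). arXiv:1806.06375.

\bibitem[Jou88]{Jou} J.-L. Journ\'e. A regularity lemma for functions of several variables. \emph{Rev. Mat. Iberoamericana} 4 (1988).

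\bibitem[Kah71]{Kah} J.-P. Kahane. Sur la distribution de certaines s\'eries al\'eatoires. \emph{M\'em. Soc. Math. France} 25 (1971).

\bibitem[Kha23]{Kha} O. Khalil. Exponential mixing via additive combinatorics. arXiv:2305.00527.

\bibitem[Liv04]{Liv} C. Liverani. On contact Anosov flows. \emph{Ann. of Math.} 159 (2004).

\bibitem[PP90]{PP} W. Parry and M. Pollicott. Zeta functions and the periodic orbit structure of hyperbolic dynamics. \emph{Ast\'erisque} 187--188 (1990).

\bibitem[Pol85]{Pol} M. Pollicott. On the rate of mixing of Axiom A flows. \emph{Invent. Math.} 81 (1985).

\bibitem[PZ24]{PZ} M. Pollicott and D. Zhang. Rapid mixing for compact group extensions of hyperbolic flows. arXiv:2405.07356.

\bibitem[Sid19]{Sid} S. Siddiqi. Decay of correlations for certain isometric extensions of Anosov flows. arXiv:1908.08550.

\bibitem[Tao08]{Tao} T. Tao. Product set estimates for non-commutative groups. \emph{Combinatorica} 28 (2008).

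\bibitem[TZ23]{TZ} M. Tsujii and Z. Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. \emph{Ann. of Math.} 197 (2023).

\bibitem[Var13]{Var} P. P. Varj\'u. Random walks in compact groups. \emph{Doc. Math.} 18 (2013).

\bibitem[Wu26]{Wu} W. Wu. Exponential mixing of frame flows in negative curvature. arXiv:2612.32366.

\bibitem[Zha24]{Zha} D. Zhang. Rapid mixing and superpolynomial equidistribution for torus extensions of hyperbolic flows. arXiv:2405.11367.

\end{thebibliography}

\end{document}
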